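\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bz}{\mathbf Z}\newcommand{\zl}{\mathbf Z_\ell}\newcommand{\bc}{\mathbf C}
\newcommand{\co}{\mathcal O}\newcommand{\xx}{\mathcal X}\newcommand{\fl}{\mathcal Fl}
\newcommand{\cp}{\mathcal P}\newcommand{\ce}{\mathcal E}\newcommand{\cf}{\mathcal F}
\newcommand{\cg}{\mathcal G}\newcommand{\cs}{\mathcal S}\newcommand{\cn}{\mathcal N}
\newcommand{\kg}{\mathfrak g}\newcommand{\kt}{\mathfrak t}\newcommand{\ki}{\mathfrak i}
\newcommand{\ko}{\mathfrak o}\newcommand{\km}{\mathfrak m}\newcommand{\kp}{\mathfrak p}
\newcommand{\kq}{\mathfrak q}\newcommand{\ka}{\mathfrak a}\newcommand{\kb}{\mathfrak b}
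\newcommand{\kB}{\mathfrak B}\newcommand{\ve}{\varepsilon}\newcommand{\wt}{\widetilde}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\End}{\operatorname{End}}
\newcommand{\Hilb}{\operatorname{Hilb}}\newcommand{\FH}{\operatorname{FH}}
\newcommand{\val}{\operatorname{val}}\newcommand{\diag}{\operatorname{diag}}
\newcommand{\GL}{\mathrm{GL}}

\title{\bf Torsion in the homology of the affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the integral homology of the affine Springer fibers for $\GL_n$ has torsion, and that the torsion primes grow faster than any polynomial in $n$. Every sufficiently large prime $\ell$ occurs, for a diagonal element, with $n$ bounded by a power of $\log\ell$. The same holds for the compactified Jacobians of the spectral curves. In particular, these spaces cannot be paved by affine spaces. For the proof, we identify a direct summand of the homology with the sections of a line bundle on a flag Hilbert scheme of the plane. We then construct, in every positive characteristic, a short flag of punctual ideals which has no punctual lift to characteristic zero.
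\end{abstract}

\tableofcontents

\section{Introduction}

Let $F=\bc(\!(\ve)\!)$, $\co=\bc[\![\ve]\!]$, $G=\GL_n$ and $\kg=\mathfrak{gl}_n$. For a regular semisimple $\gamma\in\kg(\co)$, the \emph{affine Springer fiber} $\xx_\gamma$ is the ind-variety of $\gamma$-stable lattices in $F^n$ \cite{kl}. If $\gamma$ is diagonal, the group $\Lambda=\bz^n$ acts freely on $\xx_\gamma$ with projective quotient. By Laumon \cite{laumon}, $\Lambda\backslash\xx_\gamma$ is homeomorphic to the compactified Jacobian of a rational curve with the singularity $\det(y-\gamma)=0$.

Goresky, Kottwitz and MacPherson \cite{gkm1} conjectured that the rational homology of $\xx_\gamma$ is pure. The standard way to prove this is to pave $\xx_\gamma$ by affine spaces. This has been done for the equivalued elements of $\mathfrak{gl}_n$ \cite{gkm2} and for the diagonal elements of $\mathfrak{gl}_4$ \cite{chen4}; see \cite{ds} for related pavings. For general $\gamma$, Chen \cite{chen} expresses the homology by intersection complexes. He passes through the integral homology of the finite coverings of $\Lambda\backslash\xx_\gamma$, and retains only its free part. Nothing is lost when a paving exists, and we know of no earlier example of torsion for $\GL_n$. We show that the torsion is in fact very large.

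\begin{mainthm}[see \S\ref{conclusion}]\label{A}
There is a constant $C$ with the following property. For every prime $\ell>C$ and every $n\ge(\log\ell)^C$, there is a regular diagonal $\gamma\in\mathfrak{gl}_n(\co)$ such that both
$$H_*(\xx_\gamma,\bz)\quad\text{and}\quad H_*(\Lambda\backslash\xx_\gamma,\bz)$$
contain an element of order $\ell$, in even degree.
\end{mainthm}

Thus every prime between $C$ and $\exp(n^{1/C})$ occurs for $\GL_n$. This may be compared with Williamson's torsion explosion in the intersection cohomology of Schubert varieties \cite{wil}.

\begin{maincor}\label{cor}
For all large $n$, each of the groups $\GL_n$, $\mathrm{Sp}_{2n}$, $\mathrm{SO}_{2n}$, $\mathrm{SO}_{2n+1}$ has a split affine Springer fiber which admits no paving by affine spaces, and whose homology modulo $\ell$ is non-zero in some odd degree for some prime $\ell$.
\end{maincor}

The proof has two independent parts. Let $S=\operatorname{Spec}\zl[x,z^{\pm1}]$, and let $Z\subset S$ be either the line $Z_1=\{x=0\}$ or the point $Z_0=\{x=0,z=1\}$. The \emph{flag Hilbert scheme} $\FH_n(Z)$ parametrizes the flags of ideals $\co_S=I_0\supset I_1\supset\dots\supset I_n$ such that each $I_{j-1}/I_j$ has length one and is killed by the ideal of $Z$. For $\mathbf m=(m_2,\dots,m_n)$ with $m_j\ge1$, put
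$$\mathcal L^{\mathbf m}=\bigotimes_{j}\det(\co_S/I_j)^{m_j},\qquad
\gamma(\mathbf m)=\diag(0,\ve^{e_2},\dots,\ve^{e_n}),\quad e_j=m_j+\dots+m_n .$$
We say that $\mathbf m$ is \emph{very positive} if $m_2$ is large, $m_3$ is large in terms of $m_2$, and so on.

\begin{mainthm}[see \S\ref{purepart}]\label{B}
Let $\ell>2n^2$, let $\mathbf m$ be very positive and let $\gamma=\gamma(\mathbf m)$. Then $H_{\rm even}(\xx_\gamma,\zl)$ and $H_{\rm even}(\Lambda\backslash\xx_\gamma,\zl)$ have direct summands isomorphic to
$$\Gamma\big(\FH_n(Z_1),\mathcal L^{\mathbf m}\big)\quad\text{and}\quad\Gamma\big(\FH_n(Z_0),\mathcal L^{\mathbf m}\big)$$
respectively.
\end{mainthm}

\begin{mainthm}[see \S\ref{nolift}]\label{C}
For every prime $\ell$ there is a complete flag of ideals of $\overline{\mathbf F}_\ell[\![x,y]\!]$, of length bounded by a fixed polynomial in $\log\ell$, which has no lift to characteristic zero with $x$ nilpotent on the quotients.
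\end{mainthm}

Theorem \ref{C} says that $\FH_n(Z)$ is not flat over $\zl$, and Theorem \ref{B} turns this into torsion. The bound on the length is essential, as Theorem \ref{B} needs $\ell>2n^2$. For the same reason Theorem \ref{A} leaves out finitely many primes. We do not make $C$ or $\mathbf m$ explicit, and we do not address purity with rational coefficients.

Theorem \ref{B} is guided by the conjectures of Gorsky, Negu\c t and Rasmussen \cite{gnr} on link homology, and by the correspondence of Gorsky, Kivinen and Oblomkov \cite{gko} between affine Springer fibers and coherent sheaves. With complex coefficients, the bimodules of Proposition \ref{bimodule} were determined by Boixeda Alvarez and Losev \cite{bl}, following Kivinen \cite{kiv}. The descent in Proposition \ref{ss} is modelled on DeBacker's proof of homogeneity \cite{deb}. Recently Su \cite{su} used an excess intersection on Hilbert schemes to find odd rational classes in the homology of an algebraic knot.

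Components in positive characteristic are known for Hilbert schemes of points in high dimension, by Jelisiejew \cite{jel}. On surfaces, nested Hilbert schemes are known to have non-reduced components \cite{gggl}. As in Vakil's work \cite{vakil}, our obstruction is a configuration of points and lines. Like Jelisiejew, we enlarge the object to exclude unwanted deformations. But we cannot add variables. Instead we add branches to a plane curve, and use them to force a given step of the flag to remain annihilated by a given curvilinear ideal.

\subsection*{Notations and conventions}

\paragraph{(1)} $T$ is the diagonal torus, $W$ the Weyl group, $\wt W=\Lambda\rtimes W$, and $I$ is the standard Iwahori subgroup, with Lie algebra $\ki$. We write $\fl_\gamma$ for the affine Springer fiber in $G(F)/I$.

\paragraph{(2)} In \S\S2--3 we assume $\ell>n$. Homology has coefficients in $\zl$, and we fix $\zl(1)\cong\zl$. We put
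$$\zl[\mathbf x]=\zl[x_1,\dots,x_n]=H^*(BT),\qquad \Delta=\prod_{i<j}(x_i-x_j),$$
$$H=H_n=\zl[\mathbf x]\rtimes\wt W=\zl[\mathbf x,z_1^{\pm1},\dots,z_n^{\pm1}]\rtimes W .$$
The ring $H$ is noetherian, of global dimension at most $2n+1$.

\paragraph{(3)} For a prestack $\mathcal Y$, let $D(\mathcal Y)$ be the category of sheaves defined in \cite[\S5]{bkv}, by extension along $!$-pull-backs from affine schemes of finite type. For an ind-finitely presented proper morphism $f$, the functor $f^!$ has a left adjoint $f_!$ which commutes with all $!$-pull-backs \cite[Prop.~5.3.7]{bkv}. The construction and this property follow formally from the theory in finite type, and we use them with coefficients in $\zl$; compare \cite[\S10]{zhu}. The dualizing sheaf is denoted by $\omega$.

\section{The affine Springer sheaves}

Let $\kB=[\kg(F)/G(F)]$. For an $I$-stable lattice $\mathfrak V\subset\kg(F)$, the morphism $[\mathfrak V/I]\to\kB$ is ind-finitely presented and proper. Let $\cs_{\mathfrak V}$ be the direct image of $\omega$. Put $\cs_d=\cs_{\ve^{-d}\ki}$ and $\cs=\cs_0$. The $!$-fiber of $\cs_d$ at $\gamma$ computes $H_*(\fl_{\ve^d\gamma})$.

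\subsection{Morphisms between the affine Springer sheaves}

Let $B_d=\Hom^*(\cs,\cs_d)$ for $d\ge0$, and fix a regular $s\in\kt$. For regular $\gamma\in\kt[\ve]$, the $T$-fixed points of $\fl_\gamma$ are the elements of $\wt W$. So the localization theorem identifies $H_*^T(\fl_\gamma)[\Delta^{-1}]$ with $H[\Delta^{-1}]$.

\begin{lem}\label{hom}
\emph{(1)} Evaluation at the base point of $\fl_s$ is an isomorphism $B_d\cong H^T_*(\fl_{\ve^ds})$ of free $\zl[\mathbf x]$-modules. Hence $B_d\subset H[\Delta^{-1}]$ and $B_0=H$.

\emph{(2)} For every regular $\gamma\in\kt[\ve]$, an element $b\in B_d$ acts on the localized equivariant homology as right multiplication by $b$.
\end{lem}

\begin{proof}
By adjunction, $B_d=\Hom^*(\omega,\cs_d|_{[\ki/I]})$. The Bruhat decomposition filters this restriction. The graded pieces are the direct images of $\omega$ under the maps
$$I\times^{I\cap wIw^{-1}}(\ki\cap\ve^{-d}w\ki w^{-1})\longrightarrow\ki,\qquad w\in\wt W .$$
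Each contributes a free $\zl[\mathbf x]$-module of rank one in even degrees, generated by the fundamental class. The map is smooth over $s$, because $\ki=[\ki,\xi]+\kt(\co)$ for every $I$-conjugate $\xi$ of $s$. Its fiber there is the intersection of $\fl_{\ve^ds}$ with a Bruhat cell, which is an affine space \cite{gkm2}. The relative dimensions are bounded independently of $w$, so $\Hom$ commutes with the colimit along the filtration. Restriction to $s$ is an isomorphism on each graded piece, and (1) follows.

For (2), apply the localization theorem in the family over the regular elements of $\bigoplus_{j\le e}\ve^j\kt$. This base is connected, so the operator induced by $b$ does not depend on $\gamma$. As $b$ is a morphism on $\kB$, the operator commutes with $\zl[\mathbf x]$ and with the left action of the normalizer of $T(F)$. It is therefore a right multiplication.
\end{proof}

Thus $M_\gamma=H_*(\fl_\gamma)$ is a right $H$-module. Homothety by $\ve^d$ identifies $\End^*(\cs_d)$ with $H$, and $B_d$ is a sub-bimodule of $H[\Delta^{-1}]$.

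\begin{lem}\label{levi}
\emph{(1)} $H_*(\xx_\gamma)=M_\gamma e$, where $e$ is the averaging idempotent of $W$.

\emph{(2)} If $\gamma'\in\mathfrak{gl}_{n-1}(\co)$ is regular semisimple and topologically nilpotent, then
$$M_{\diag(\gamma',1)}=\big(M_{\gamma'}\otimes\zl[z_n^{\pm1}]\big)\otimes_{H_{n-1}\otimes H_1}H_n .$$
\end{lem}

\begin{proof}
The Grothendieck--Springer map has degree $n!$. So the direct image of $\omega$ from $[\kg(\co)/G(\co)]$ is a summand of $\cs$. On the fixed points of $\fl_s$ the corresponding idempotent is $e$, whence (1).

Let $L=\GL_{n-1}\times\GL_1$ and $\gamma_0=\diag(0,1)$. Let $\kB'$ be the substack of $[\mathfrak l(F)/L(F)]$ on which the two characteristic polynomials are integral and congruent to those of $\gamma_0$ modulo $\ve$. Lattices stable under such elements split. Hence $\cs|_{\kB'}$ is a direct sum of copies of $\cs^L|_{\kB'}$. They are embedded by $j_w:gI_L\mapsto gwI$, where $w$ runs over the minimal representatives of $W_L\backslash W$.

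The endomorphisms of $\cs^L|_{\kB'}$ are computed as in Lemma \ref{hom}, on the fiber of $\ki_L\to\kt$ over $\gamma_0$. The cells are smooth over $\kt$ with affine spaces as fibers, so we find $H_{n-1}\otimes H_1$ again. Consequently a morphism $\cs^L|_{\kB'}\to\cs|_{\kB'}$ is determined by its effect on the localized homology at $\gamma_0+\ve s$. There $j_w$ is right multiplication by $w$. So $j_1$ is $H_{n-1}\otimes H_1$-linear, and $j_w$ is $j_1$ followed by $w$. Now take the fiber at $\diag(\gamma',1)$.
\end{proof}

\subsection{A spectral sequence}

\begin{prop}\label{ss}
For $\gamma\in\ki$ and $d\ge0$, there is a natural spectral sequence
$$E^2_{a,b}=\operatorname{Tor}^H_a(M_\gamma,B_d)_b\Longrightarrow H_{a+b}(\fl_{\ve^d\gamma}).$$
\end{prop}

\begin{proof}
Let $\mathcal C$ be the thick subcategory generated by $\cs$ and by the objects whose restriction to $[\ki/I]$ is zero. For $\cf\in\mathcal C$, the evaluation map
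$$\gamma^!\cs\otimes_{R\End(\cs)}R\Hom(\cs,\cf)\to\gamma^!\cf$$
is an isomorphism, since this holds for the generators. Given $\cs_d\in\mathcal C$, the proposition is the K\"unneth spectral sequence. We show that $\cs_{\mathfrak V}\in\mathcal C$ for every Moy--Prasad lattice $\mathfrak V=\kg_{a,-r}$, with $r\ge0$ and $a$ in the closed alcove of $I$.

Suppose not, and let $r$ be the infimum of the values for which this fails. The alcove is compact modulo the center. So there are a point $a$ and a lattice $\mathfrak V$ with
$$\cs_{\mathfrak V}\notin\mathcal C,\qquad \kg_{a,-r+}\subset\mathfrak V\subset\kg_{a,-r},\qquad \ki\subset\mathfrak V .$$
Let $G_a$ be the reductive quotient of the parahoric subgroup at $a$, with Borel subgroup $B$, and let $E=\kg_{a,-r}/\kg_{a,-r+}$. Pull-back to $\kg_{a,-r}$ followed by direct image defines an exact functor $\operatorname{Ind}:D([E/G_a])\to D(\kB)$. For a $B$-stable subspace $E'\subset E$, let $K_{E'}$ be the direct image of $\omega$ from $[E'/B]$. Then $\operatorname{Ind}K_{E'}$ is the sheaf attached to the preimage of $E'$ in $\kg_{a,-r}$.

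The space $E$ consists of the representations, of a fixed dimension, of a union of cyclic and linear quivers. Its nilpotent cone has finitely many orbits, with connected stabilizers. The flag of kernels of the powers gives a resolution $G_a\times^PE_{h\ge1}$ of each orbit closure. Here $h$ is a dominant cocharacter, $P$ its parabolic subgroup, and $E_{h\ge1}$ the sum of the positive weight spaces. The direct image of $\omega$ from this resolution is a summand of $K_{E_{h\ge1}}$. By induction on the orbits, these direct images generate the equivariant constructible complexes supported on the nilpotent cone.

Suppose $r>0$. The preimage of $E_{h\ge1}$ is $\kg_{a+\eta h,-r+\eta}$ for small $\eta>0$, so its sheaf lies in $\mathcal C$. Hence $\operatorname{Ind}$ sends the constructible complexes supported on the nilpotent cone to $\mathcal C$. An element of $\kg_{a,-r}$ with non-nilpotent image in $E$ has an eigenvalue of valuation $-r$, and is not conjugate into $\ki$. By base change, $\operatorname{Ind}$ of a $*$-extension from the complement of the nilpotent cone restricts to zero on $[\ki/I]$. The localization triangle gives $\cs_{\mathfrak V}\in\mathcal C$, a contradiction.

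Suppose $r=0$. Then $E=\operatorname{Lie}G_a$, and the image $E'$ of $\mathfrak V$ contains $\kb$. The Fourier transform of the conic sheaf $K_{E'}$ is supported on the nilpotent cone. Transforming back, $K_{E'}$ lies in the thick subcategory generated by the direct images of $\omega$ from the stacks $[\operatorname{Lie}P/P]$. These are summands of $K_\kb$, as $n!$ is invertible. Since $\operatorname{Ind}K_\kb=\cs$, we have again a contradiction.
\end{proof}

\section{The affine Springer fibers and the flag Hilbert schemes}

\subsection{Haiman's work}

Let $\Hilb^n$ be the Hilbert scheme of $S$, and let $\co(1)$ be the determinant of the tautological bundle. Let
$$\Hilb^{n-1}\times S\xleftarrow{\ \alpha\ }\Hilb^{n-1,n}\xrightarrow{\ \beta\ }\Hilb^n$$
be the nested Hilbert scheme. Let $\mathsf X_n\subset\Hilb^n\times S^n$ be the isospectral Hilbert scheme. The direct image $\cp=\cp_n$ of its structure sheaf on $\Hilb^n$ is a sheaf of left $H$-modules.

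\begin{thm}[Haiman \cite{hai}, Bridgeland--King--Reid \cite{bkr}]\label{haiman}
The sheaf $\cp$ is locally free. It generates the derived category of $\Hilb^n$, and $R\Hom(\cp,\cp)=H$. Moreover $\cp_n=R\beta_*\alpha^*(\cp_{n-1}\boxtimes\co_S)$, compatibly with $H_{n-1}\otimes H_1$.
\end{thm}

The last assertion is the inductive step in Haiman's proof that $\mathsf X_n$ is Gorenstein. These results hold over fields of characteristic zero or greater than $n$; see \cite[Thm.~3.11, Cor.~3.12]{gro} and \cite[\S1.2]{mrv}. They pass to $\zl$ as follows. Let $\mathcal T$ be the tautological bundle. Over such a field, $\cp$ is the quotient of $\mathcal T^{\otimes n}$ by the kernel of the pairing given by multiplication and alternation, and the induced pairing is perfect. Over $\zl$ this pairing thus has constant rank on a reduced scheme. So the quotient is locally free and commutes with base change. The other assertions can then be checked on the two fibers.

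Where $\Delta\ne0$, the scheme $\mathsf X_n$ is a $W$-torsor over $\Hilb^n$, and $\Delta$ trivializes $\co(1)$. This embeds $\Hom(\cp,\cp(d))$ in $H[\Delta^{-1}]$.

\begin{prop}\label{bimodule}
For $d\ge1$ we have $B_d=\Hom(\cp,\cp(d))$.
\end{prop}

\begin{proof}
Each side is the intersection of its localizations at the height one primes of $\zl[\mathbf x]$. Indeed, $B_d$ is free. The other side is the space of sections of a vector bundle on $\mathsf X_n$, which is Cohen--Macaulay and equidimensional over $\zl[\mathbf x]$. Only the primes $(x_i-x_j)$ need checking. There both sides are induced from the case $n=2$: the first by the localization theorem, the second by the local product structure of $\mathsf X_n$.

So let $n=2$. Put $u=x_1-x_2$, $z=z_1/z_2$, $R=\zl[\mathbf x,z_1^{\pm1},z_2^{\pm1}]$ and $J=(u,1-z)$. Let $e_\pm$ be the two idempotents of $W$. Then $\mathsf X_2$ is the blow-up of $J$, and $\cp=\co\oplus\co(1)$. Hence
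$$C_d:=\Hom(\cp,\cp(d))=u^{-d}(J^de_++J^{d-1}e_-).$$
Let $\partial_i=u^{-1}(1-s_i)$ for the two simple affine reflections $s_0,s_1$. We find $C_1=H+H\partial_0+H\partial_1$ and $C_d=C_1^d$. So $C_d$ is the left $H$-module generated by the products of at most $d$ of the $\partial_i$.

A Schubert variety of dimension at most $d$ lies in $\fl_{\ve^ds}$, and its localized class is such a product, up to sign. Thus $C_d\subset B_d$. The cell of $\fl_{\ve^ds}$ indexed by $w$ has dimension $l=\min(d,\operatorname{length}w)$, and all its tangent weights are $\pm u$. Take a reduced decomposition $w=w'w''$ with $w''$ a product of $l$ simple reflections. The element $w'\partial_{w''}\in C_d$ is $\pm u^{-l}w$ plus lower terms for the Bruhat order. These elements therefore form a basis of $B_d$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}\label{purepart}

Choose an automorphism $\sigma$ of $\bc$ which acts on $\zl(1)$ by a primitive $(\ell-1)$-th root of unity $\zeta$. It acts on all our constructions when $\gamma$ is defined over $\mathbf Q$. By localization, it acts by $\zeta^i$ in homological degree $2i$ of $H$ and $B_d$.

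We say that a graded module $M$ has \emph{amplitude} $\le J$ if
$$M_i=\bigoplus_{0\le j\le J,\ j\equiv i\bmod2}M_i^{(j)},\qquad \sigma-\zeta^{(i-j)/2}\text{ locally nilpotent on }M_i^{(j)} .$$
For $J<2\ell-3$ these eigenvalues are distinct modulo $\ell$. The decomposition is then functorial, and it passes to subquotients and extensions. We call $M^{(0)}$ the \emph{pure part}.

\begin{lem}\label{pure}
Suppose $M_\gamma$ has amplitude $\le J$, with $J+2n+1<2\ell-3$. Then $M_{\ve^d\gamma}$ has amplitude $\le J+2n+1$, and $M^{(0)}_{\ve^d\gamma}=M^{(0)}_\gamma\otimes_HB_d$.
\end{lem}

\begin{proof}
In Proposition \ref{ss}, the group $\operatorname{Tor}_a(M^{(j)}_\gamma,B_d)$ lies in the part of index $a+j$, and $a\le2n+1$. The differentials commute with $\sigma$ and lower the total degree by one. So they lower the index by one. The part of index $0$ lies in the column $a=0$. It could only be hit from a part of index $1$ with $a\ge2$, and there is none.
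\end{proof}

Put $\gamma^{(1)}=0$ and $\gamma^{(j)}=\ve^{m_j}\diag(\gamma^{(j-1)},1)$, so that $\gamma^{(n)}=\gamma$. By Lemmas \ref{levi} and \ref{pure}, $M_\gamma$ has amplitude $\le n^2+2n$. The pure parts $N_j$ of the $M_{\gamma^{(j)}}$ satisfy, with $Z=Z_1$,
\begin{equation}\label{rec}
N_1=\Gamma(\co_Z),\qquad N_j=\big(N_{j-1}\otimes\Gamma(\co_Z)\big)\otimes_{H_{j-1}\otimes H_1}B_{m_j}.
\end{equation}
The pure part of $H_*(\xx_\gamma)$ is $N_ne$.

The Cartan--Leray spectral sequence of $\xx_\gamma\to\Lambda\backslash\xx_\gamma$ has $n+1$ columns, and $n^2+3n<2\ell-3$. As in Lemma \ref{pure}, the pure part of $H_*(\Lambda\backslash\xx_\gamma)$ is the module of $\Lambda$-coinvariants of $N_ne$. Our identifications are natural for the centralizer of $\gamma$. So the $j$-th generator of $\Lambda$ acts by $z$ on the $j$-th factor $\Gamma(\co_Z)$, and taking coinvariants replaces $Z_1$ by $Z_0$ in \eqref{rec}.

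It remains to compute \eqref{rec} for either $Z$. Put $m_1=0$, and define sheaves on the $\Hilb^j$ by
$$\cg_1=\co_Z,\qquad\cg_j=\beta_*\alpha^*\big(\cg_{j-1}(m_{j-1})\boxtimes\co_Z\big).$$
We claim that $N_j=R\Hom(\cp_j,\cg_j(m_j))$. Assume this for $j-1$, and let $N=(N_{j-1}\otimes\Gamma(\co_Z))\otimes_{H_{j-1}\otimes H_1}H_j$. By Theorem \ref{haiman},
$$N\otimes_{H_j}\cp_j=\mathcal H^0R\beta_*L\alpha^*\big(\cg_{j-1}(m_{j-1})\boxtimes\co_Z\big)=\cg_j .$$
The last equality is Serre vanishing for large $m_{j-1}$, since $\co(1)$ on $\Hilb^{j-1}$ is $\beta$-ample. For $j=2$ it holds because $\beta$ is finite. Take a finite presentation of $N$. Proposition \ref{bimodule} and Serre vanishing give $N\otimes_{H_j}B_m=R\Hom(\cp_j,\cg_j(m))$ for large $m$. This proves the claim. As $e\cp=\co$, we get $N_ne=\Gamma(\cg_n(m_n))$.

Finally, let $Y_j$ be the scheme of flags $I_j\supset\dots\supset I_n$ whose steps are killed by the ideal of $Z$. For large $m_{j-1}$, the formation of $\cg_j$ commutes with the base change $Y_j\to\Hilb^j$. By the projection formula,
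$$\Gamma\Big(Y_j,\ \cg_j|_{Y_j}\otimes\bigotimes_{i\ge j}\det(\co_S/I_i)^{m_i}\Big)$$
is independent of $j$. It is $\Gamma(\FH_n(Z),\mathcal L^{\mathbf m})$ for $j=1$, and $N_ne$ for $j=n$. \qed

\section{Liftings of chains of lattices}

From now on $\ell$ is any prime, $k=\overline{\mathbf F}_\ell$ and $A=k[\![x,y]\!]$. Lifts are taken over an arbitrary complete discrete valuation ring $\ko$ of characteristic zero, with residue field $k$ and uniformizer $\varpi$. Put $\wt A=\ko[\![x,y]\!]$. A \emph{lift of a flag} $(I_j)$ of ideals of finite colength is a flag $(\wt I_j)$ in $\wt A$ reducing to it, such that each $\wt A/\wt I_j$ is finite free over $\ko$, with $x$ acting nilpotently. Polynomial bounds are independent of $\ell$.

\subsection{Marked chains}

A \emph{lattice} is an $A$-module, finite free over $k[\![x]\!]$, on which $y$ has characteristic polynomial $\prod_b(y-\phi_b)$. We require $\phi_b\in xk[x]$ and $\val(\phi_b-\phi_{b'})\le3$ for $b\ne b'$. The $\phi_b$ are the \emph{branches}. A \emph{chain} is a sequence of lattices $L_0\supsetneq\dots\supsetneq L_n$ of the same rank $N$. Its \emph{size} is $N+\dim L_0/L_n$.

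A \emph{mark} on a step $L_a/L_{a+1}$ is a pair $(\phi,\kappa)$, with $\phi$ a branch and $1\le\kappa\le3$, such that $(y-\phi,x^\kappa)$ kills the step. The mark is \emph{free} if the step is free over $k[x]/x^\kappa$, and \emph{cyclic} if it is free of rank one. A step carries at most one mark.

A \emph{lift of a marked chain} is a chain of $\wt A$-modules $\wt L_a$, free over $\ko[\![x]\!]$ and reducing to the given chain, such that:
\begin{enumerate}
\item[(i)] $x$ is nilpotent on $\wt L_0/\wt L_n$;
\item[(ii)] $y$ has characteristic polynomial $\prod(y-\tilde\phi_b)$, where $\tilde\phi_b\in x\ko[\![x]\!]$ lifts $\phi_b$, and each $\tilde\phi_b-\tilde\phi_{b'}$ is a power of $x$ times a unit;
\item[(iii)] the lift of a step marked $(\phi,\kappa)$ is killed by $(y-\tilde\phi,x^\kappa)$.
\end{enumerate}
The steps of a lift are finite free over $\ko$. This section proves the following.

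\begin{thm}\label{emulate}
For every marked chain there is a complete flag of ideals of $A$, of length polynomial in the size of the chain, such that if the flag lifts then so does the marked chain.
\end{thm}

Divide the branches into two groups, so that $L_0[1/x]=K'\oplus K''$. Put $\rho=6N(N+1)$. A \emph{run on $K''$} is a sequence of members of the chain of the form $P\oplus x^{\rho j}\Theta$, $0\le j\le N\rho+1$, with $P\subset K'$ and $\Theta\subset K''$. Runs on $K'$ are defined in the same way. By (ii), the decomposition lifts to $\wt L_0[1/x]=\wt K'\oplus\wt K''$.

\begin{lem}\label{split}
In any lift, some member of a given run is the direct sum of its intersections with $\wt K'$ and $\wt K''$.
\end{lem}

\begin{proof}
The projectors onto the branches lie in $x^{-3N}\wt A$. Choose a basis of eigenvectors $\epsilon_b$ of $\wt L_0[1/x]$ over the principal ring $\ko[\![x]\!][1/x]$. Let $L^{(j)}$ be the lift of the $j$-th member, with scalars extended to $\mathsf R=(\operatorname{Frac}\ko)[\![x]\!]$. Let $v_b(j)$ and $v'_b(j)$ be the least valuations of the $\epsilon_b$-coordinate on the $j$-th member and on $L^{(j)}$. Then $v'_b\le v_b$.

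The determinant of a basis of the lifted member is a unit of $\ko[\![x]\!][1/x]$, so it has the same valuation in both fibers. This valuation is at least $\sum v_b$ and at most $\sum v'_b+3N^2$. Hence $v'_b\ge v_b-3N^2$, and
$$\bigoplus_bx^{v_b(j)+3N}\mathsf R\epsilon_b\subset L^{(j)}\subset\bigoplus_bx^{v_b(j)-3N^2}\mathsf R\epsilon_b .$$
At each step of the run, $v_b$ increases by $\rho$ on $K''$ and is constant on $K'$. So the projection of $L^{(j+1)}$ to the second summand lies in $L^{(j)}$. Also, the intersection of $L^{(j)}$ with the first summand decreases at most $N\rho$ times. If it is the same for $j$ and $j+1$, then $L^{(j+1)}$ contains its projection to the first summand, so it splits. The splitting descends to the lifted member, which is $L^{(j+1)}\cap\wt L_0[1/x]$.
\end{proof}

Let $Q=L_a/L_{a+1}$ be a step marked $(\phi,\kappa)$, and put $K'=L_0[1/x]$. We add new branches
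$$K''=\bigoplus_ik(\!(x)\!)e_i,\qquad ye_i=(\phi+\lambda_ix^\kappa)e_i,$$
with distinct general $\lambda_i\in k$. A \emph{window} is a chain in $K'\oplus K''$ from some $L_a\oplus\Theta$ to some $L_{a+1}\oplus\Theta'$. It must contain a run on $K''$ with $P=L_a$, and later one with $P=L_{a+1}$. To \emph{insert} it, form the chain consisting of
\begin{itemize}
\item a run on $K'$ ending at $L_0\oplus\Theta$, and the members $L_t\oplus\Theta$ for $t\le a$;
\item the window;
\item the members $L_t\oplus\Theta'$ for $t>a$, and a run on $K'$ starting at $L_n\oplus\Theta'$.
\end{itemize}
The old steps other than $Q$ keep their marks.

\begin{lem}\label{insert}
A lift of the new chain gives a lift $(\wt L_t)$ of the old one, except perhaps for the mark on $Q$. Moreover, $\wt L_a$ and $\wt L_{a+1}$ are the $\wt K'$-components of split members of the two runs in the window.
\end{lem}

\begin{proof}
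Choose a split member in each of the four runs. The first is $\wt P\oplus\wt\Theta$. For $t\le a$, the lift of $L_t\oplus\Theta$ lies in it and maps onto $\wt\Theta$, by Nakayama's lemma. So its intersection $\wt L_t$ with $\wt K'$ lifts $L_t$, and the successive quotients are unchanged. The module $\wt L_a$ contains the $\wt K'$-component of the second split member. Both lift $L_a$, so they are equal.

Dually, the fourth split member has a component $\wt\Theta'$ lifting $\Theta'$. For $t>a$, this is a direct $\ko[\![x]\!]$-summand of the lift of $L_t\oplus\Theta'$. The quotient $\wt L_t$ is the projection to $\wt K'$. It lifts $L_t$, and the successive quotients are unchanged. Finally $\wt L_{a+1}$ is contained in, hence equal to, the $\wt K'$-component of the third split member.
\end{proof}

Suppose $Q=\Theta_1/\Theta_2$ for lattices in $K''$. Let $\Gamma=L_a\times_Q\Theta_1$, and suppose that it is a member of the window between the two runs. Its lift $\wt\Gamma$ maps onto $\wt L_a$, and contains $\wt L_{a+1}$ as a direct $\ko[\![x]\!]$-summand. Hence $\wt\Theta_2=\wt\Gamma\cap\wt K''$ lifts $\Theta_2$, the projection $\wt\Theta_1$ of $\wt\Gamma$ to $\wt K''$ lifts $\Theta_1$, and
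\begin{equation}\label{graph}
\wt Q:=\wt L_a/\wt L_{a+1}\cong\wt\Theta_1/\wt\Theta_2 .
\end{equation}

\subsection{A lemma of linear algebra}

Let $Q_0$ have basis $w_1,\dots,w_d$, and let $V$ have basis $e_1,\dots,e_\nu$, where $\nu=2d(2d+3)$. Let $\lambda=\diag(\lambda_i)$, with distinct entries. Consider spaces $U_j$, $j\in\bz$, almost all zero, with $U_0=V\oplus Q_0$. For $j\ne0$, $U_j$ is spanned by some of the $e_i$, and each $e_i$ occurs for an interval of indices $j$. Define $X_j,Y_j:U_j\to U_{j+1}$ by $X_je_i=e_i$ and $Y_je_i=\lambda_ie_i$ if $e_i$ occurs in both spaces. They kill the other $e_i$ and $Q_0$.

\begin{lem}\label{linear}
For any $J\ge2$ we can choose the $U_j$, with $U_j=V$ for $0<|j|\le J$ and $U_j=0$ for $|j|\ge J+\nu$, and complete flags in them, so that the following holds. If $A_j,B_j\in\End(U_j)$ strictly lower the flags and
\begin{equation}\label{system}
A_{j+1}Y_j+X_jB_j-B_{j+1}X_j-Y_jA_j=0\quad\text{for all }j,
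\end{equation}
then all the $A_j$ and $B_j$ vanish.
\end{lem}

\begin{proof}
\emph{The spaces with $j\ne0$.} Here the flag is given by an ordering of the basis, so the entry $(i,i')$ of $A_j,B_j$ is allowed when $e_i$ precedes $e_{i'}$. For $j=\pm1$ take the order $e_\nu,\dots,e_1$. Reverse the order each time $|j|$ increases. For $j\ge J$, delete the last vector in passing to $j+1$. For $j\le-J$, delete the first vector in passing to $j-1$.

If $(i,i')$ is allowed at $j$, then $e_{i'}$ occurs at $j-1$ and $e_i$ occurs at $j+1$. For $|j|\ge2$ the entry is not allowed at $j\pm1$. Then \eqref{system} gives $\lambda_{i'}(A_j)_{ii'}=(B_j)_{ii'}=\lambda_i(A_j)_{ii'}$, so it vanishes. The same argument applies at $j=\pm1$ once we know that $A:=A_0$ and $B:=B_0$ vanish.

Write $A$ in blocks, with $A_{VQ}:Q_0\to V$ and so on. The equations next to $j=0$ give
\begin{equation}\label{blocks}
A_{ii'}=B_{ii'}=0\ \ (i<i'),\quad B_{ii}=\lambda_iA_{ii},\quad B_{VQ}=\lambda A_{VQ},\quad B_{QV}=A_{QV}\lambda .
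\end{equation}

\emph{The flag in $U_0$.} Cut $1,\dots,\nu$ into consecutive groups of $2d$ indices, numbered $0,\dots,2d+2$. In each group let $u_i$ run through $w_1,w_1,w_2,w_2,\dots,w_d,w_d$. The indices $l$ of group $0$ are the \emph{leaders}. The \emph{followers} of $l$ are the indices of group $l+1$. Put $f_i=e_i+u_i$ if $i$ is not a leader, and
$$f_l=e_l+u_l+\sum_{i\text{ follows }l}e_i .$$
The flag is given by the ordered basis $f_1,\dots,f_\nu,w_1,\dots,w_d$. In the dual basis, $f_i^*=e_i^*-e_l^*$ if $i$ follows $l$, and $f_i^*=e_i^*$ otherwise.

Let $z_i\in Q_0^*$ be the $i$-th row of $A_{VQ}$. If $i$ follows $l$, the equations $f_i^*Af_i=f_i^*Bf_i=0$ and \eqref{blocks} give $(\lambda_i-\lambda_l)z_l(u_i)=0$. Hence $z_l=0$. Then $e_l^*A$ kills $Q_0$, kills $f_i$ for $i>l$ by \eqref{blocks}, and kills $f_i$ for $i\le l$ by the flag condition. So $e_l^*A=0$, and likewise $e_l^*B=0$. It follows that for all $t$,
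\begin{equation}\label{Af}
Af_t=\sum_{i<t}z_i(u_t)f_i,\qquad Bf_t=\sum_{i<t}\lambda_iz_i(u_t)f_i .
\end{equation}
Put $a_t=A_{QQ}-\sum_{i<t}u_i\otimes z_i$ and $b_t=B_{QQ}-\sum_{i<t}\lambda_iu_i\otimes z_i$. If $t$ is not a leader, the $Q_0$-components of \eqref{Af} give $A_{QV}e_t=-a_tu_t$ and $B_{QV}e_t=-b_tu_t$. Therefore
\begin{equation}\label{col}
(b_t-\lambda_ta_t)u_t=0 .
\end{equation}

Follow the entry $(p,q)$ of the pair $(a_t,b_t)$ as $t$ increases. It jumps only after an index with $u_t=w_p$, and then by $-z_t(w_q)(1,\lambda_t)$. Two successive jumps with sum zero both vanish.

If $p\ne q$, then \eqref{col} makes the entry zero at each pair of indices with $u_t=w_q$ outside group $0$. Between two successive such pairs there are exactly two jumps, so they vanish. If $p=q$, then a jump preserves \eqref{col}, so the entry is zero between any two successive occurrences of $w_p$ outside group $0$. Thus $a_t=b_t=0$ from the first index of group $2$ to the first index of the last group. In particular $z_i=0$ and $A_{QV}e_i=0$ for all the followers $i$.

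Now \eqref{Af} for a leader $l$ gives $(B_{QQ}-\lambda_lA_{QQ})u_l=0$. Each $w_q$ occurs for two leaders, so $A_{QQ}=B_{QQ}=0$. Hence $(a_t,b_t)$ vanishes at both ends of group $1$, and the $z_i$ of this group vanish.

Finally, $a_{\nu+1}$ and $b_{\nu+1}$ are the maps induced on $U_0/\langle f_i\rangle$. So their entries with $p\ge q$ vanish. Those with $p<q$ vanish by \eqref{col}, since the last $w_q$ comes after the last $w_p$. Hence the $z_i$ of the last group vanish too. So $A$ and $B$ kill $Q_0$, and by \eqref{Af} they are zero.
\end{proof}

\subsection{Removal of the marks}

\begin{prop}\label{remove}
For every marked chain there is an unmarked chain of polynomially bounded size, such that if the latter lifts then so does the former.
\end{prop}

\begin{proof}
We proceed in three rounds. In each round we insert a window for each of the marks present at its start, one after another. By Lemma \ref{insert}, it suffices to show that the marks placed on the window force the mark $(\phi,\kappa)$ on $Q$.

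\emph{First round: from arbitrary marks to free marks.} Write $Q=\bigoplus_ik[x]/x^{\kappa_i}$ with $\kappa_i\le\kappa$. Let $\Theta_1=\bigoplus k[\![x]\!]e_i$ and $\Theta_2=\bigoplus x^{\kappa_i}k[\![x]\!]e_i$, so that $Q=\Theta_1/\Theta_2$. The window consists of a run, the members
$$L_a\oplus x^{-\kappa}\Theta_2\ \supset\ \Gamma\ \supset\ L_{a+1}\oplus x^\kappa\Theta_1,$$
and another run. The two displayed steps are $x^{-\kappa}\Theta_2/\Theta_2$ and $\Theta_1/x^\kappa\Theta_1$. We give them the free mark $(\phi,\kappa)$.

In a lift, intersect the first step with $\wt K''$, and project the second to $\wt K''$. By Nakayama's lemma and the marks, they become $x^{-\kappa}\wt\Theta_2/\wt\Theta_2$ and $\wt\Theta_1/x^\kappa\wt\Theta_1$. Both are killed by $y-\tilde\phi$. So $\wt\Theta_1$ and $\wt\Theta_2$ are stable under $\eta=(y-\tilde\phi)/x^\kappa$. The eigenvalues of $\eta$ lie in $\ko[\![x]\!]$ and have distinct residues $\lambda_i$. Hence both modules are direct sums of eigenmodules. By \eqref{graph}, $\wt Q$ is a direct sum of modules of ranks $\kappa_i$ with $x$ nilpotent. It is killed by $x^\kappa$, and so by $y-\tilde\phi=x^\kappa\eta$.

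\emph{Second round: from free marks to cyclic marks.} Write $R=k[x]/x^\kappa$ and $Q=R\otimes Q_0$, with $\dim Q_0=d$. Add $\nu$ branches and apply Lemma \ref{linear}. Let $[s_i,t_i)$ be the interval on which $e_i$ occurs, and put
$$G_j=P_j\oplus\bigoplus_ix^{\kappa\min(\max(j,s_i),t_i)}k[\![x]\!]e_i ,$$
where $P_j=L_a$ for $j\le0$ and $P_j=L_{a+1}$ for $j>0$. Then $G_j/G_{j+1}=R\otimes U_j$. The operators $x^\kappa$ and $y-\phi$ induce $1\otimes X_j$ and $1\otimes Y_j$. Take $J$ large enough that there is a run within $[-J,-1]$ and another within $[d+1,J]$. The window is the refinement of $(G_j)$ by the flags of the lemma, tensored with $R$. All its steps receive the cyclic mark $(\phi,\kappa)$.

In a lift, $X=x^\kappa$ and $Y=y-\tilde\phi$ kill all the steps of the window. Let $A_j,B_j$ be the operators they induce on $\wt G_j/\wt G_{j+1}$. These strictly lower the lifted flags. Choose a basis adapted to the window. The block $(j+1,j)$ of $XY=YX$ is a linear system for the $A_j,B_j$, with coefficients in $\ko$. Its reduction is \eqref{system} tensored with $\End_k(R)$, which is injective. So $A_j=B_j=0$: the operators $X$ and $Y$ send $\wt G_j$ into $\wt G_{j+1}$.

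We claim that $\wt L_a\subset\wt G_0$. Otherwise some $v\in\wt L_a$ has a non-zero image in $\wt G_j/\wt G_{j+1}$, with $-J\le j<0$. The map induced by $X^d$ from this quotient to $\wt G_{j+d}/\wt G_{j+d+1}$ is injective, since it is so modulo $\varpi$. But $x$ is nilpotent on $\wt Q$, which has rank $\kappa d$. So $X^dv\in\wt L_{a+1}\subset\wt G_d$, a contradiction. We obtain a map $\wt Q\to\wt G_0/\wt G_1$. It is injective because it is so modulo $\varpi$. Hence $X$ and $Y$ kill $\wt Q$.

\emph{Third round: removal of the cyclic marks.} Add one branch $\phi'$, with $\Theta_1=k[\![x]\!]e_1$ and $Q=\Theta_1/x^\kappa\Theta_1$. The window consists of a run, the members $L_a\oplus\Theta_1\supset\Gamma\supset L_{a+1}\oplus x^\kappa\Theta_1$, and another run. It has no marks. By \eqref{graph}, $y-\tilde\phi'$ kills $\wt Q$. So does $x^\kappa$, since $\wt Q$ has rank $\kappa$. By (ii) we have $\tilde\phi'\equiv\tilde\phi\bmod x^\kappa$, and the mark holds.

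\emph{The size.} In a given round, the number of insertions is at most the size at the start of the round. The number of branches added by each is polynomial in that size. Each insertion increases the length by a polynomial in the total number of branches. So each round changes the size polynomially.
\end{proof}

\subsection{From chains to flags}

\begin{proof}[Proof of Theorem \ref{emulate}]
By Proposition \ref{remove} we may assume that there are no marks. Let $f=\prod_b(y-\phi_b)$ and $A_f=A/(f)$, of rank $N$. If $\psi\in xk[x]$ and $f(x,\psi)\equiv0\bmod x^e$, the \emph{test} $(\psi,e)$ is the sequence
$$x^hA_f\supset x^h(y-\psi,x^e)A_f\supset x^{h+e}A_f .$$
Starting from $h=0$, we string together the following tests:
\begin{itemize}
\item $(\phi_b,10N)$ for each $b$;
\item $(\psi,\val f(x,\psi))$ for each $b\ne b'$, where $\psi=\phi_b+\mu x^{\val(\phi_b-\phi_{b'})}$ with general $\mu\in k$. Here $\val f(x,\psi)\le3N$.
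\end{itemize}
We continue with a copy of the chain inside the last member. This can be done with polynomial colength, since every lattice is isomorphic to one between the normalization of $A_f$ and $x^{3N}$ times it. Take preimages in $A$, and refine to a complete flag.

Suppose the flag lifts. By Weierstrass preparation, the smallest lifted ideal contains a monic polynomial $\tilde f\in\ko[\![x]\!][y]$ lifting $f$. Dividing by $(\tilde f)$ gives a lift of the chain satisfying (i). We must prove (ii).

The lift of $x^hA_f$ is cyclic. So the first step of the test $(\psi,e)$ lifts to $\wt A/(y-\tilde\psi,x^e)$, for some lift $\tilde\psi\in\ko[\![x]\!]$ of $\psi$. Thus $\tilde f(x,\tilde\psi)\equiv0\bmod x^e$. Let $\tilde\psi_b$ come from the tests of the first kind. The $x$-adic valuation can only drop under lifting, so $\val(\tilde\psi_b-\tilde\psi_{b'})\le3$. Lagrange interpolation gives
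$$\tilde f\equiv\prod_b(y-\tilde\psi_b)\bmod x^{7N}.$$
A test of the second kind now gives $\sum_c\val(\tilde\psi-\tilde\psi_c)\ge\sum_c\val(\psi-\phi_c)$. So equality holds term by term. Taking $c=b,b'$, we get $\val(\tilde\psi_b-\tilde\psi_{b'})\ge\val(\phi_b-\phi_{b'})$. Hence $\tilde\psi_b-\tilde\psi_{b'}$ is a power of $x$ times a unit.

It follows that $\partial_y\tilde f(x,\tilde\psi_b)$ is a unit times a power of $x$, of exponent at most $3N$. Hensel's lemma gives roots $\tilde\phi_b\equiv\tilde\psi_b\bmod x^{7N}$ of $\tilde f$, lifting the $\phi_b$. They have the same constant term, which lies in $\varpi\ko$. After a translation of $y$ it is zero.
\end{proof}

\section{A flag which does not lift}

\subsection{A configuration and a vector bundle}

\begin{lem}\label{net}
There is a configuration of $O(\log\ell)$ points and lines in $\mathbf P^2(k)$ which cannot be lifted to $\mathbf P^2(\ko)$ with all its incidences.
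\end{lem}

\begin{proof}
This is von Staudt's construction. Choose integers $1=a_0,\dots,a_h=\ell$, with $h\le2\log_2\ell$, such that each $a_i$ with $i>0$ is a sum $a_j+a_{j'}$ of earlier terms. Let $\Sigma\subset k$ be the set of their residues; it contains $0$. In affine coordinates $(u,v)$, take the line at infinity and the lines $u=a$, $v=a$, $u+v=a$ for $a\in\Sigma$. Take their three points at infinity, the points $(a,0)$ and $(0,a)$, and the points $(a_j,a_{j'})$.

In a lift we may assume that the points at infinity, and the lines $u=0$ and $v=0$, are the standard ones. The points $(a,0)$ and $(0,a)$ show that the three lines labelled $a$ lift to $u=\theta(a)$, $v=\theta(a)$, $u+v=\theta(a)$, with the same $\theta(a)$. The other points give $\theta(a_i)=a_i\theta(1)$. So $\ell\theta(1)=\theta(0)=0$. But $\theta(1)$ is a unit.
\end{proof}

Let $V=k^3$. Write the points as lines $V_1,\dots,V_s\subset V$, and the lines as kernels of $\xi_1,\dots,\xi_r\in V^*$. Choose distinct $c_1,\dots,c_s\in k$, and put
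$$\km=(x,y),\qquad\kp_i=(y-c_ix,x^2),\qquad\kq_i=(y-c_ix,x^3).$$
Let $Y_1$ be the blow-up of $\operatorname{Spec}A$ at the origin, with exceptional curve $E_0$. Let $Y_2$ be its blow-up at the points $p_i$ where the strict transforms of the lines $y=c_ix$ meet $E_0$, with exceptional curves $E_i$. Let $Y$ be the blow-up of $Y_2$ at the points $q_i$ where these lines meet the $E_i$, with exceptional curves $E'_i$. Up to invertible ideals, $\kp_i$ generates the ideal of $p_i$ on $Y_1$, and $\kq_i$ generates that of $q_i$ on $Y_2$. On $Y$, the divisor $D=E_0+\sum E_i$ satisfies
$$D\cdot E_0=D\cdot E_i=-1,\qquad D\cdot E'_i=1 .$$

Let $\Delta_i\subset Y$ be the strict transform of $y=c_ix+x^2$. It meets $E_i$ transversally, and no other exceptional curve. Put
$$\ce=\ker\Big(V\otimes\co_Y\to\bigoplus_i(V/V_i)\otimes\co_{\Delta_i}\Big).$$
Then $\ce|_{E_0}=V\otimes\co$ and $\ce|_{E_i}=\co\oplus\co(-1)^2$. The summand $\co$ has fiber $V_i$ at $E_0\cap E_i$. We have
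\begin{equation}\label{rigid}
\Hom(\ce(-D),\ce|_D)=0 .
\end{equation}
Indeed, $\mathcal End(\ce)(D)$ has no sections on $E_0$. On $E_i$ its summands have degree $\le0$, so a section vanishing at $E_0\cap E_i$ is zero.

The image $\xi_t(\ce)\subset\co_Y$ is invertible. Its restriction $\mathcal Q_t$ to $D$ has degree $0$ on $E_0$, and degree $-1$ on $E_i$ if $\xi_t(V_i)=0$. Let $\ce_t=\ker(\ce\to\mathcal Q_t)$. We get a sequence of vector bundles
$$\cg_0\supset\cg_1\supset\dots\supset\cg_{2r},\qquad\cg_{2t}=\ce(-tD),\quad\cg_{2t-1}=\ce_t(-(t-1)D).$$
On every exceptional curve their summands have degree $\ge-r$.

The closed fiber of $Y$ is a reduced tree of rational curves. By the theorem on formal functions, a bundle is globally generated if its restriction to each exceptional curve is. We also use two standard facts \cite[\S7]{lip}. For globally generated bundles, the map $\Gamma(\cn)\otimes\Gamma(\cn')\to\Gamma(\cn\otimes\cn')$ is onto. The direct images of such a bundle on $Y_1$ and $Y_2$ are globally generated.

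Let $\kb_1,\dots,\kb_{7s}$ be the concatenation, over all $i$, of the sequences
$$\km,\ \kp_i,\ \km,\ \kq_i,\ \km,\ \kp_i,\ \km ,$$
and let $\ka$ be their product. The line bundle $\ka\co_Y$ has positive degree on every exceptional curve. So $\ka^{r+j}\cg_j$ is globally generated. Let $M_j$ be its module of sections. It is a submodule of $P=\Gamma(\ce)$, which is reflexive and hence isomorphic to $A^3$. Consider the sequence
\begin{equation}\label{chain}
P\supset M_0\supset\kb_1M_0\supset\kb_2\kb_1M_0\supset\dots\supset\ka M_0\supset M_1\supset\kb_1M_1\supset\dots\supset\ka M_{2r}.
\end{equation}
Every member other than $P$ is the module of sections of a globally generated bundle on $Y$. The last one contains $\ka^{3r+1}\km^rP$, hence $\km^hP$ with $h$ polynomial in $\log\ell$.

Choose three products $f_1,f_2,f_3$ of $h$ general forms $y-\lambda x$. Divide all the members by $\bigoplus f_\iota A\subset A^3$, and add to each the fixed summand $\bigoplus_iA/(y-c_ix)$. We obtain a chain of lattices, of size polynomial in $\log\ell$. Mark each step $N/\kb N$ by $(c_ix,\kappa)$, where $\kb=(y-c_ix,x^\kappa)$.

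\subsection{Proof of Theorem \ref{C}}\label{nolift}

By Theorem \ref{emulate}, it suffices to show that this marked chain does not lift. Suppose that it does. The quotient of its first member by its last is then a quotient of $\wt A^3$. Taking preimages, we lift \eqref{chain} to submodules of $\wt A^3$ with $\ko$-flat quotients.

Let $\tilde\phi_i$ lift the branch $c_ix$. We use it to define $\tilde\km,\tilde\kp_i,\tilde\kq_i,\tilde\ka$, the sections $\tilde p_i,\tilde q_i$, and the blow-ups $\wt Y_1,\wt Y_2,\wt Y$. By the marks and Nakayama's lemma, the lift of each marked step $N\supset\kb N$ is $\wt N\supset\tilde\kb\wt N$.

Call a subsheaf of $\co^3$ \emph{flat} if the quotient is $\ko$-flat. This property is unchanged on multiplying by the ideal of a relative Cartier divisor.

\begin{lem}\label{blowup}
Let $\wt\Sigma$ be the completion of a smooth surface over $\ko$ along a section with ideal $\tilde{\mathfrak n}$, and let $\pi:\wt\Sigma'\to\wt\Sigma$ be the blow-up of the section. Suppose that $\wt\cf$ and $\tilde{\mathfrak n}\wt\cf$ are flat subsheaves of $\co^3$. Suppose that the reduction satisfies $\cf=\pi_*(\cf\co_{\Sigma'})$. Then $\wt\cf\co_{\wt\Sigma'}$ is flat.
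\end{lem}

\begin{proof}
Take a minimal resolution $0\to\co^\nu\xrightarrow{\wt\Phi}\co^\mu\to\wt\cf\to0$. As $\wt\cf/\tilde{\mathfrak n}\wt\cf$ is $\ko$-flat, the entries of $\wt\Phi$ lie in $\tilde{\mathfrak n}$. So on $\wt\Sigma'$ it extends to $\wt\Phi':\co(\wt E)^\nu\to\co^\mu$, where $\wt E$ is the exceptional divisor.

On the special fiber, let $\mathcal K=\ker(\co^\mu\to\cf\co_{\Sigma'})$. It is locally free, and the hypothesis gives $R^1\pi_*\mathcal K=0$. The bundle $\mathcal K|_E$ embeds in $\co_E^\mu$ and has no $H^1$, so its summands are $\co$ or $\co(-1)$. Its sections lift to $\pi_*\mathcal K$, whose elements vanish on $E$ by minimality. Thus $\mathcal K|_E=\co(-1)^\nu$ and $\mathcal K\cong\co(E)^\nu$. This shows that $\operatorname{coker}\Phi'=\cf\co_{\Sigma'}$.

Hence $\operatorname{coker}\wt\Phi'\to\co^3$ is injective modulo $\varpi$. So it is injective with $\ko$-flat cokernel. Its image is $\wt\cf\co_{\wt\Sigma'}$.
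\end{proof}

We claim that $\wt M_j\co_{\wt Y}$ is flat. Fix $i$, and let $\wt N$ be the member following $\wt M_j$ at which the $i$-th group of seven steps begins. The hypothesis on the reduction in Lemma \ref{blowup} always holds below, since we deal with direct images of globally generated bundles. The four modules
$$\wt N,\qquad\tilde\kp_i\tilde\km\wt N,\qquad\tilde\kq_i\tilde\kp_i\tilde\km^2\wt N,\qquad\tilde\kq_i\tilde\kp_i^2\tilde\km^3\wt N$$
are each followed in the chain by their product with $\tilde\km$. By the lemma they generate flat subsheaves on $\wt Y_1$. Apply the lemma at $\tilde p_i$ to the first two, and to the last two. It shows that $\wt N$ and $\tilde\kq_i\wt N$ generate flat subsheaves on $\wt Y_2$, over a neighbourhood of $p_i$. Apply it once more at $\tilde q_i$. Then $\wt N\co_{\wt Y}$ is flat over this neighbourhood. There $\wt N$ and $\wt M_j$ differ by an invertible ideal. Away from the $p_i$, it suffices to apply the lemma to $\wt M_j$. The claim follows.

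Thus the sheaves $\wt\cg_j=\wt M_j\co_{\wt Y}\otimes(\tilde\ka\co_{\wt Y})^{-r-j}$ form a decreasing sequence of vector bundles lifting the $\cg_j$. Put $\wt\ce=\wt\cg_0$. By \eqref{rigid} and semicontinuity, the map $\wt\cg_{2t}\to\wt\cg_{2t-2}|_{\wt D}$ is zero. By Nakayama's lemma, $\wt\cg_{2t}=\wt\cg_{2t-2}(-\wt D)$. So $\wt\cg_{2t}=\wt\ce(-t\wt D)$ for all $t$. After untwisting, $\wt\cg_{2t-2}/\wt\cg_{2t-1}$ is therefore a line bundle $\wt{\mathcal Q}_t$ on $\wt D$ lifting $\mathcal Q_t$. All the $\wt{\mathcal Q}_t$ are quotients of the \emph{same} bundle $\wt\ce|_{\wt D}$.

The bundle $\wt\ce|_{\wt E_0}$ is trivial, say $\wt V\otimes\co$. As $\wt{\mathcal Q}_t$ has degree zero on $\wt E_0$, it is defined there by a linear form $\tilde\xi_t$ on $\wt V$ lifting $\xi_t$. The module $H^0(\wt E_i,\wt\ce)$ is free of rank one. Its value at $\wt E_0\cap\wt E_i$ is a line $\wt V_i\subset\wt V$ lifting $V_i$. If $\xi_t(V_i)=0$, then $\wt{\mathcal Q}_t$ has no sections on $\wt E_i$, and so $\tilde\xi_t(\wt V_i)=0$. We have lifted the configuration of Lemma \ref{net}, a contradiction. \qed

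\subsection{Consequence for the affine Springer fibers}\label{conclusion}

\begin{proof}[Proof of Theorem \ref{A}]
Let $n_0$ be the length of the flag of Theorem \ref{C}. If $C$ is large enough, then $n_0\le(\log\ell)^C$ and $2n_0^2<\ell$ for all $\ell>C$. With $y=z-1$, the flag is a $k$-point of $\FH_{n_0}(Z)$, for $Z=Z_0$ and for $Z=Z_1$. If this scheme were flat over $\zl$, the point would lift to some $\ko$, and $x$ would be nilpotent on the lifted quotients. So the $\ell$-torsion subsheaf $\mathcal T$ of its structure sheaf is non-zero.

The scheme is projective over an affine scheme. The bundles $\det(\co_S/I_j)$ are globally generated, and their product is ample. So $\Gamma(\mathcal T\otimes\mathcal L^{\mathbf m})\ne0$ when all the $m_j$ are large. By Theorem \ref{B}, for very positive $\mathbf m$ and $\gamma_0=\gamma(\mathbf m)$, the spaces $\xx_{\gamma_0}$ and $\Lambda\backslash\xx_{\gamma_0}$ both have $\ell$-torsion in even degree.

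For $n>n_0$, take $\gamma=\diag(\gamma_0,1,2,\dots,n-n_0)$. Then $\xx_\gamma=\xx_{\gamma_0}\times\bz^{n-n_0}$, and the quotient by the lattice is unchanged.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A space paved by affine spaces has free homology. Torsion of order $\ell$ in degree $2i$ gives a non-zero class modulo $\ell$ in degree $2i+1$. This settles the case of $\GL_n$.

Each of the other groups has $\GL_n$ as a Levi subgroup. With $\gamma$ as above, the roots outside the Levi subgroup take unit values on $1+\gamma$. So the affine Springer fiber of $1+\gamma$ coincides with that for $\GL_n$ \cite{kl}, which is $\xx_\gamma$.
\end{proof}

\end{document}
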